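# Asymptotics for the number of Steiner triple systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the number of Steiner triple systems on $n$ labelled points up to a factor $1+O(1/n)$. Earlier results left an uncertainty of $\exp(n^{2-c})$. The probability that a triple belongs to a random system is described by a multiplicative model fitted to marginal equations. The linearized equations are well posed, and this is shown to force the model, with computable corrections, to hold to high order. It follows also that a uniformly random system is $O(1/n)$-spread and contains a fixed partial system of $k$ triples with probability $(1+O(1/n))n^{-k}$. The formula is compared with the known counts for $n\le21$.

## 1. Introduction

A Steiner triple system of order $n$ is a family of three-element subsets of $[n]=\{1,\dots,n\}$ that covers every pair exactly once. Such systems exist precisely when $n\equiv1,3\pmod 6$, which we assume throughout. Let $\mathrm{STS}(n)$ be their number. Wilson (1974) conjectured that $\mathrm{STS}(n)=(n/e^2+o(n))^{n^2/6}$. Linial and Luria (2013) proved the upper bound and Keevash (2018) the lower bound. Their methods give $\log \mathrm{STS}(n)$ with an error $O(n^{2-c})$ for a small $c>0$; see Kwan (2020). To our knowledge no asymptotic formula for $\mathrm{STS}(n)$ itself has been available. We prove that

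$$
\mathrm{STS}(n)=\bigl(1+O(n^{-1})\bigr)\sqrt{3\cdot2^{\,n-1}}\;\exp\Bigl(\frac n{12}+\frac{19}{72}\Bigr)\Bigl(\frac n{e^2}\Bigr)^{n(n-1)/6}.\tag{1.1}
$$

The guiding idea comes from Lee, Mammen, Nielsen and Park (2015), who estimate a density that is a product of three lower-dimensional factors by matching its marginals. Because the factors are identifiable, the linearized marginal equations have an inverse that is bounded in the supremum norm. Whatever the linearization misses is of second order. We apply this to the probability of a triple, modelled as a product of three factors, one for each of its pairs.

Our setting differs from theirs in two respects. First, the product form has to be proved. What holds exactly is that the number of completions of a partial system depends only on the pairs it covers. This suffices to carry out the linearization on moments, expressing each centered moment through moments of higher order. Second, there is no consistent preliminary estimator. Its place is taken by a bound for moments of order proportional to $n^2$, together with an induction along a path of multigraphs.

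Besides (1.1), we obtain two results on a uniformly random system. It contains any given $k$ triples with probability at most $(C/n)^k$, for every $k$. Keevash (2022) and Jain and Pham (2024) constructed special distributions with this property. For fixed $k$ we also find the probability asymptotically. The transference method of Kwan (2020) applies to events of extremely high probability and does not give such estimates.

Several tools are borrowed. Kuperberg, Lovett and Peled (2017) counted designs of large index by a local limit theorem; see also Barvinok and Hartigan (2010). Our path starts in that regime. Octahedra and the lattice of signed designs go back to Graver and Jurkat (1973). Counting through ratios that solve a stable recursion follows Liebenau and Wormald (2024), and improving a rough bound through a hierarchy of moment equations is familiar from random matrices (Borot and Guionnet, 2013). We also use the entropy method of Radhakrishnan (1997) and Linial and Luria (2013), the large deviation method of Chatterjee and Varadhan (2011), and the passage to an extremal set used by Alweiss, Lovett, Wu and Zhang (2021). For related counting results, see Eberhard, Manners and Mrazović (2019) and H. Lee (2026).

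Section 2 sets up the model and Section 3 the method. The main results are in Section 4, and Section 5 compares (1.1) with exact counts. Proofs of the theorems are in the Appendix.

## 2. The model

Put $N=\binom n2$ and $\nu=n-2$. A multigraph is a vector $d=(d_v)$ of nonnegative integers indexed by the pairs $v\subset[n]$. The $d_v$ *edges* on $v$ are distinguishable. A triple $t$ of points is identified with its three pairs and has incidence vector $1_t$. A *triangle* consists of one edge on each pair of a triple. Let $Z(d)$ be the number of partitions of the edges into triangles, so that $\mathrm{STS}(n)=Z(\mathbf 1)$. Write $V=\sum_vd_v$ and $\Delta=V/n$.

We model the probability that a triangle $f$ on $xyw$ belongs to a uniformly random partition $\mathcal M$ by $p_f=p_{xyw}=r_{xy}r_{xw}r_{yw}$. Each edge $\alpha$ is covered once, so we require $\sum_{f\ni\alpha}p_f=1$, that is,

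$$
\sum_{w\ne x,y}d_{xw}d_{yw}\,r_{xy}r_{xw}r_{yw}=1\quad\text{for all pairs }xy.\tag{2.1}
$$

At a solution, the derivative of the left side with respect to $\log r$ is $I+T$, where
$$(T\delta)_{xy}=\sum_{w\neq x,y}d_{xw}d_{yw}p_{xyw}(\delta_{xw}+\delta_{yw}).$$

The products $p_f$ identify the positive factors $r_v$. To see this, take eight points called $x,y,1,\dots,6$ and put
$$\mathcal A=\{x12,x34,x56,y23,y45,y61,135\},\qquad \mathcal B=\{xy1,\dots,xy6,123,345,561\}.$$
Then
$$
\sum_{t\in\mathcal B}1_t-\sum_{t\in\mathcal A}1_t=6\cdot1_{xy}.\tag{2.2}
$$

**Remark 1.** Complex factors are identified only up to a finite group. If $z_{xy}z_{xw}z_{yw}=1$ for all triples, then $z_v^6=1$ by (2.2). The component of order two has the form $s_xs_y$ with $s_x=\pm1$. The component of order three takes equal values on disjoint pairs, so it is constant. The group therefore has $\iota=3\cdot2^{n-1}$ elements. By duality, the lattice $\mathfrak L$ generated by the $1_t$ consists of the integer vectors with even degrees and with sum divisible by three.

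We work with multigraphs that have product form away from one point.

**(A1)** There are a point $o$, a number $\lambda\ge1$ and numbers $\lambda_x\in[\lambda,7\lambda]$, $x\ne o$, such that $d_{xy}=\lambda_x\lambda_y$ and $\lambda^2\le d_{oy}\le49\lambda^2$ for distinct $x,y\ne o$.

Put $s=\sum_{x\ne o}\lambda_x$ and $\lambda_o=\sum_yd_{oy}/s$. Define probability vectors on $[n]\setminus\{o\}$ by $\pi_w=\lambda_w/s$ and $\pi'_w=d_{ow}/(s\lambda_o)$. Let $\pi^v=\pi'$ if $o\in v$, and $\pi^v=\pi$ otherwise. Note that $\Delta\asymp\lambda^2n$. From now on $n$ is large, $C$ denotes absolute constants, and estimates are uniform over (A1).

**Theorem 1.** *Assume (A1) and fix $k$. For every real vector $d'\ge0$ with $\|d'-d\|_1\le k$, the equations (2.1) for $d'$ have a solution with*
$$r_{xy}=(1+O(1/n))\,s^{-1/3}(\lambda_x\lambda_y)^{-1/2},\qquad \|(I+T)^{-1}\|_\infty=O(1).$$
*Moreover, $\sum_w|d'_{xw}d'_{yw}p_{xyw}-\pi^{xy}_w|=O(1/n)$.*

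## 3. Methodology

We first construct an approximation of $\log Z$. For the moment fix $n$. On the open cone of positive combinations of the $1_t$, (2.1) has a unique positive solution, smooth in $d$, since it is the moment equation of a full exponential family. Put $\mu_t=\prod_{v\in t}d_vr_v$ and $\theta_t=\sum_{v\in t}\theta_v$. Cauchy's formula gives

$$
Z(d)=e^{V/3}\prod_v\frac{d_v!}{(d_vr_v)^{d_v}}\int_{[-\pi,\pi]^N}\exp\Bigl\{\sum_t\mu_t(e^{i\theta_t}-1-i\theta_t)\Bigr\}\frac{d\theta}{(2\pi)^N}.\tag{3.1}
$$

Let $V\to\infty$ with $d\in\mathfrak L$ and $d/V$ in a compact subset of the cone. By Remark 1 the integrand has $\iota$ equal nondegenerate peaks. Laplace's method and Stirling's series give a uniform asymptotic expansion

$$
\log Z(d)\sim\log\iota+F_0(d)+F_1(d)+F_2(d)+\cdots,\tag{3.2}
$$

where
$$F_0=-\sum_vd_v\log r_v-\tfrac23V,\qquad \partial_vF_0=-\log r_v,\qquad F_1=-\tfrac12\log\det(I+T).$$
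For $g\ge1$ the function $F_g$ is smooth and homogeneous of degree $1-g$. Put $R=F_0+\dots+F_{100}$. We shall show that $\log\iota+R$ remains accurate at $d=\mathbf 1$ as $n\to\infty$.

To study ratios of values of $Z$, attach a variable $u_\alpha$ to each edge. When $Z(d)>0$, define a linear functional on polynomials by

$$
L(u^\Gamma)=\frac{Z(d-\Gamma)}{Z(d)\prod_{\alpha\in\Gamma}r_\alpha}
$$

for edge sets $\Gamma$, and let $L$ vanish on monomials with a repeated variable. Put $X_f=\prod_{\alpha\in f}u_\alpha$ and $Y_f=X_f-1$. For a list $S$ of triangles, repetitions allowed, $X_S$, $Y_S$ and $p_S$ denote products over $S$. If $S$ is a set, then $P(S\subset\mathcal M)=p_SL(X_S)$. Classifying partitions by the triangle that covers $\alpha$ gives the marginal equation

$$
\sum_{f\ni\alpha}p_fL(Y_f\Phi)=0\quad\text{if }\Phi\text{ does not involve }u_\alpha.\tag{3.3}
$$

We now linearize, assuming (A1). Let $e$ be a triangle on $xyz$ with $y,z\ne o$. Draw $x',y',z'$ independently from $\pi^{yz},\pi^{xz},\pi^{xy}$, conditioned on all six points being distinct. Complete $e$ to an octahedron with antipodal pairs $xx',yy',zz'$, drawing each of the nine new edges uniformly on its pair. The other faces are
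$$g_1=xy'z',\quad g_2=x'yz',\quad g_3=x'y'z,$$
$$f_0=x'y'z',\quad f_1=x'yz,\quad f_2=xy'z,\quad f_3=xyz'.$$
They satisfy
$$
X_eX_{g_1}X_{g_2}X_{g_3}=X_{f_0}X_{f_1}X_{f_2}X_{f_3},\tag{3.4}
$$
which can be rearranged as
$$
\begin{aligned}
Y_e={}&X_{f_2}X_{f_3}Y_{f_0}Y_{f_1}-X_eX_{g_1}Y_{g_2}Y_{g_3}\\
&+X_{f_2}X_{f_3}(Y_{f_0}+Y_{f_1})+X_{f_2}Y_{f_3}+Y_{f_2}-X_eX_{g_1}(Y_{g_2}+Y_{g_3})-X_eY_{g_1}.
\end{aligned}
$$

Let $\Phi$ be a polynomial in the variables of an edge set $\Gamma$ disjoint from $e$, and put
$$\rho=\frac1n+\frac{|\Gamma|}V+\max_{w\in\{x,y,z\}}\frac{\deg_\Gamma(w)}\Delta .$$
Each of the seven terms in the second line is some $Y_h$ times a monomial, and $h$ has a primed point that the monomial does not involve. The edge $\alpha$ of $h$ opposite this point is not in the monomial, and it lies in $\Gamma$ with probability $O(\rho)$. Given everything that does not involve this point, the law of $h$ is within $O(1/n)$ of $(p_f)_{f\ni\alpha}$ in total variation, by Theorem 1. Hence (3.3) yields

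$$
L(Y_e\Phi)=E\,L\bigl[(X_{f_2}X_{f_3}Y_{f_0}Y_{f_1}-X_eX_{g_1}Y_{g_2}Y_{g_3})\Phi\bigr]+\sum_Qc_QL(Y_Q\Phi),\tag{3.5}
$$

where $Q$ runs over lists of at most four triangles and $\sum|c_Q|=O(\rho)$. Thus one centered factor can be exchanged for at least two.

## 4. Theoretical properties

The next two theorems require a rough lower bound, which will later be supplied by induction.

**(A2)** $\log Z(d)\ge F_0(d)-V/\sqrt n$.

**Theorem 2.** *Assume (A1) and (A2). Let $K$ be a sufficiently large constant and $n\ge n_0(K)$. Then $L(X_S)\le K^{|S|}$ for all $S$. Furthermore, $|L(Y_S)|\le K^{-|S|}$ if $S$ consists of at most $(\log n)^2$ edge-disjoint triangles.*

**Theorem 3.** *Assume (A1) and (A2), and fix $k$. If $a$ is the multigraph formed by at most $k$ edge-disjoint triangles of $d$, then*
$$\log Z(d-a)-\log Z(d)=R(d-a)-R(d)+O(n^{-50}).$$

Here $R$ is extended by continuity if $d-a$ has zero entries. The final theorem is unconditional.

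**Theorem 4.** *Formula (1.1) holds as $n\to\infty$ with $n\equiv1,3\pmod6$. A uniformly random Steiner triple system $\mathcal M$ satisfies $P(S\subset\mathcal M)\le(C/n)^{|S|}$ for every set $S$ of triples. If $S$ consists of a fixed number $k$ of triples, no two sharing a pair, then*
$$
P(S\subset\mathcal M)=(n-2)^{-k}\Bigl\{1+\frac{\sum_xk_x^2-2k-\tau(S)}n+O(n^{-2})\Bigr\}.\tag{4.1}
$$
*Here $k_x$ is the number of triples of $S$ containing $x$, and $\tau(S)$ is the number of triangles in the graph covered by $S$.*

**Remark 2.** It follows that the number of subsystems of order seven is asymptotically Poisson with mean $1/168$. Indeed, there are $(1+o(1))n^7/168$ Fano planes on $[n]$. Any $b$ lines of a Fano plane, $1\le b\le 6$, cover more than $b$ points. So by (4.1), collections of distinct planes that are not point-disjoint contribute $O(1/n)$ to each factorial moment.

## 5. Numerical properties

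Table 1 compares (1.1), without its error factor, with the known counts. For $n=19$ and $21$ we use $n!$ times the number of isomorphism classes, found by Kaski and Östergård (2004) and Heinlein and Östergård (2023). Systems with nontrivial automorphisms do not affect the digits shown. At these two orders the relative error is about $0.1\%$ and $0.2\%$. The table plays no part in the proofs.

*Table 1. Natural logarithms of the count and of its approximation*

| $n$ | 7 | 9 | 13 | 15 | 19 | 21 |
|---|---|---|---|---|---|---|
| $\mathrm{STS}(n)$ | 3.401 | 6.733 | 20.904 | 31.730 | 62.469 | 82.613 |
| Formula (1.1) | 3.097 | 6.702 | 20.744 | 31.697 | 62.468 | 82.611 |

## Appendix

### A.1. Proof of Theorem 1

At $r^0_{xy}=s^{-1/3}(\lambda_x\lambda_y)^{-1/2}$, the terms of (2.1) for $d'$ differ from the $\pi^{xy}_w$ by $O(1/n)$ in total. So the residual is $O(1/n)$, and the derivative in $\log r$ is within $O(1/n)$ of the operator
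$$\delta\mapsto\Bigl(\delta_{xy}+\sum_w\pi^{xy}_w(\delta_{xw}+\delta_{yw})\Bigr)_{xy},$$
with diagonal entries read as zero. Given $b$, put $b_x=\sum_w\pi_wb_{xw}$ and $\bar b=\sum_x\pi_xb_x$. For $x,y\ne o$ define
$$\delta_{xy}=b_{xy}-\tfrac12(b_x+b_y)+\tfrac13\bar b,$$
$$c_y=b_{oy}-\sum_w\pi'_w\delta_{yw},\qquad \delta_{oy}=c_y-\tfrac12\sum_w\pi'_wc_w.$$
The operator maps $\delta$ to $b+O(\|b\|_\infty/n)$. Hence the derivative has a bounded inverse in the supremum norm. It is also Lipschitz near $\log r^0$, with a bounded constant. The Newton–Kantorovich theorem gives a solution within $O(1/n)$ of $\log r^0$, and all the assertions follow. ∎

### A.2. Proof of Theorem 2

The proof rests on three claims. The first two are as follows.

**(i)** For every edge set $\Gamma$,
$$L(u^\Gamma)\le\exp\Bigl\{o(V)+C\sum_x\deg_\Gamma(x)^2/\Delta\Bigr\}.$$
In particular, $L(X_S)\le e^{o(V)}C^{|S|}$.

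**(ii)** Let $0<\beta<1$, $0<\gamma\le\gamma_0(\beta)$ and $n\ge n_0(\beta,\gamma)$. Suppose that all triangles of $U$ and $S$ are mutually edge-disjoint, that $|U|\le2\gamma V$ and $\beta\gamma V\le|S|\le2\gamma V$, and that each point lies in at most $\gamma\Delta/\beta$ members of $S$. Then $|L(X_UY_S)|\le\beta^{\gamma V}$.

For the third, take $K$ large and put
$$K'=2(K+1),\qquad\varepsilon=K^{-10},\qquad\beta=K^{-300},\qquad\vartheta=K^{200}\gamma,$$
with $\gamma$ sufficiently small in terms of $K$. Given $U$ and a list $S$, the *load* $\ell(x)$ is the number of members of $U$ and $S$ containing $x$, divided by $\Delta$. Let $\ell(f)$ be the largest load of a point of $f$. Give $f\in S$ the weight $\omega_f=K'$ if it shares an edge with another member of $U$ or $S$, and otherwise
$$\omega_f=\min\{K',\ \varepsilon(1+\ell(f)/\vartheta)\}.$$
Put $\omega(S)=\prod_{f\in S}\omega_f$.

**(iii)** Suppose that $|U|\le\gamma V/2$, $M\ge1$ and $L(X_UX_Q)\le MK^{|Q|}$ for all $Q$. Then $|L(X_UY_S)|\le CK^3M\omega(S)$ whenever $|S|\le\gamma V$.

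We first deduce the theorem. Choose $U$ to maximize $L(X_U)K^{-|U|}$, and put $M=L(X_U)$. Then $M\ge K^{|U|}$, so $|U|=o(V)$ by (i). Also
$$
L(X_Q)\le MK^{|Q|-|U|}\quad\text{for all }Q.\tag{A.1}
$$
Thus (iii) applies, with this $M$, to any set of at most $|U|$ triangles in place of $U$. If $U$ is empty, (A.1) and (iii) prove the theorem. Suppose that it is not.

Call a point *ordinary* if it differs from $o$ and lies in at most $\vartheta\Delta/2$ triangles of $U$. All but $o(n)$ points are ordinary. If some point lies in more than $\vartheta\Delta/2$ triangles of $U$, let $x$ be such a point. Then all but $o(\Delta)$ of these triangles have two ordinary points. Otherwise every triangle of $U$ has two ordinary points, and we let $x$ be the third point of one of them.

*Case 1: $U$ covers at most half of the edges at $x$.* Take $e\in U$ on $xyz$ with $y,z$ ordinary. Multiply (3.4) by $X_{U-e}$, apply $L$ and take expectations. With probability $1-O(\vartheta)$, the faces $g_2,g_3$ on the left and $f_0,f_1$ on the right have weight at most $2\varepsilon$. By (iii), replacing their factors $X$ by $1$ changes either side by $O(K^5\varepsilon M)$. Hence
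$$E\,L(X_UX_{g_1})=E\,L(X_{U-e}X_{f_2}X_{f_3})+O(K^{-5}M).$$
The edge of $g_1$ on $xy'$ is asymptotically uniform among the edges at $x$. By (3.3) and (A.1), the left side is at least $(1/2-o(1))M$. Similarly, the expectation on the right is $L(X_{U-e})+o(M)\le(1/K+o(1))M$. This is a contradiction.

*Case 2: $U$ covers more than half of the edges at $x$.* Split the points into two classes at random. This gives $3j$ triangles of $U$ at $x$, with $j\asymp\Delta$, whose other two points are ordinary and in different classes. Each has a *left* and a *right* edge at $x$, according to class, and a *closing* edge. A *random link* on $i$ left and $i$ right edges is obtained by matching them uniformly and closing each matched couple with a uniformly chosen edge.

We rewrite $X_U$ in $j$ steps as a sum of random terms $X_{U_1}X_\Lambda\Phi$, starting from $U_1=U$, $\Lambda=\emptyset$, $\Phi=1$. One step is as follows.

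1. Remove from $U_1$ two triangles $e,e'$, chosen uniformly among those of the $3j$ that remain. With probability $|\Lambda|/(|\Lambda|+1)$, also remove a uniformly chosen $g$ from $\Lambda$. Let $A$ be the set of removed triangles.
2. Form a set $B$ of triangles on the same edges at $x$, drawing all closing edges afresh. Join the left edge of $e'$ to the right edge of $e$, and call this triangle $h$. If there is no $g$, join the left edge of $e$ to the right edge of $e'$. Otherwise join the left edge of $e$ to the right edge of $g$, and the left edge of $g$ to the right edge of $e'$.
3. Split $X_A=X_B+(X_A-X_B)$. In the first term, a *success*, multiply $\Phi$ by $X_h$ and add $B-h$ to $\Lambda$. In the second, a *failure*, multiply $\Phi$ by $X_A-X_B$.

Conditionally on all choices of $e,e'$ and on the triangles entered in $\Phi$, the set $\Lambda$ remains a random link. Indeed, a success is the usual insertion step for a uniform bijection, and a failure exposes at most one triangle of the link. In the end $M$ is a sum, over $2^j$ patterns of successes and failures, of expectations $E\,L(X_{U_1}X_\Lambda\Phi)$. Each term expands into at most $2^j$ products of $|U|$ factors $X_f$, so it is at most $2^jM$ in absolute value.

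Consider a pattern with at most $j/4$ failures, so that $i=|\Lambda|\ge j/2$. Different links on the same edges exclude each other. Therefore, for $|Q|=|U|-i$,
$$\sum_\Lambda p_\Lambda L(X_QX_\Lambda)\le L(X_Q)\le MK^{-i}.$$
By Theorem 1, each link has conditional probability at most $p_\Lambda(C\Delta)^i/i!\le C^ip_\Lambda$. These patterns thus contribute at most $4^j(C/K)^{j/2}M<M/4$.

Now consider a pattern with more than $j/4$ failures. Call a step *bad* if two edges of $A$ at $x$ have the same other endpoint, or if a newly drawn closing edge already occurs in $U$, $\Lambda$ or $\Phi$. An ordinary point meets at most $\vartheta\Delta+O(\lambda^2)$ edges that so occur. Each new closing edge has an endpoint supplied by $e$ or $e'$, chosen among at least $j$ triangles. Given its other endpoint, it therefore equals any particular edge with probability $O(1/\Delta)$. So each step is bad with conditional probability $O(\vartheta)$. Outcomes with at least $j/60$ bad steps contribute at most $8^j(C\vartheta)^{j/60}M<M/4$ in all.

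In any other outcome, discard each failure whose step is bad or for which a closing edge of $A\cup B$ occurs a second time in the term. Each bad step accounts for at most seven discarded failures, so at least $j/8$ remain. For each of these in turn, choose an ordinary point $x'$ and, for every edge of $A$ from $x$ to a point $a$, an edge on $x'a$ not used so far. Choose no point more than $\vartheta\Delta/10$ times. This is possible because only $O(\vartheta n)$ points are excluded at each choice.

Replacing the edges at $x$ by those at $x'$ turns $A,B$ into sets $A^*,B^*$ with $X_AX_{B^*}=X_BX_{A^*}$. Hence
$$X_A-X_B=X_B(X_{A^*}-1)-X_A(X_{B^*}-1).$$
The term now expands into at most $C^j$ terms $\pm L(X_{U'}Y_S)$ with $|U'|=|U|$ and $j/8\le|S|\le3j$. Every point lies in as many members of $U'$ as of $U$, so all members of $S$ have weight at most $2\varepsilon$. By (iii), the total contribution is at most $C^jK^3(2\varepsilon)^{j/8}M<M/4$. Altogether $M<3M/4$, a contradiction. It remains to prove the claims.

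**Proof of claim (i).** For $H=d-\Gamma$ put $W(H)=Z(H)\prod_{\alpha\in H}r_\alpha$, and assume $Z(H)>0$. For a uniform partition $\mathcal M$ of $H$, $\log W(H)$ is the entropy of $\mathcal M$ plus $E\sum_{f\in\mathcal M}\log p_f$.

Give the edges independent uniform labels in $[0,1]$, and reveal their triangles in decreasing order of label. By Gibbs' inequality, an edge that is still uncovered at its turn contributes at most the logarithm of the $p$-mass of the triangles still available at it. Given $\mathcal M$ and its label $y$, the edge $\alpha$ is uncovered with probability $y^2$. A triangle at $\alpha$ that shares edges with three different members of $\mathcal M$ is then available with probability $y^6$. The other triangles at $\alpha$ have mass $O(1/n)$. With $m_\alpha=\sum_{\alpha\in f\subset H}p_f$, Jensen's inequality gives
$$\log W(H)\le\sum_{\alpha\in H}\int_0^1y^2\log(C/n+y^6m_\alpha)\,dy\le\sum_{\alpha\in H}\Bigl(\frac{m_\alpha-1}3-\frac23+o(1)\Bigr).$$

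Two adjacent edges lie in triangles of total mass $O(1/\Delta)$. Bonferroni's inequality therefore gives
$$\sum_{\alpha\in H} m_\alpha\le V-3|\Gamma|+C\sum_x\deg_\Gamma(x)^2/\Delta.$$
Thus $\log W(H)\le-2V/3+o(V)+C\sum_x\deg_\Gamma(x)^2/\Delta$. By (A2), $\log W(d)\ge-2V/3-o(V)$. Since $L(u^\Gamma)=W(H)/W(d)$, the claim follows. ∎

**Proof of claim (ii).** Put $q=\gamma^{2/3}$. In this proof $o(\cdot)$ refers to $n\to\infty$ with $\gamma$ fixed, and implied constants do not depend on $\beta$ or $\gamma$.

*Step 1: exposing a sparse graph.* Retain each edge not at $o$ with probability $q$. By Chernoff's bound we obtain an edge set $G$ with degrees $O(q\Delta)$ such that, for all point sets $A,B$, the number of oriented edges of $G$ from $A$ to $B$ is $2qV\pi(A)\pi(B)+O(V/\sqrt n)$.

Let $\mathcal E$ consist of the edges of $G$ and of $S$ that are not covered by $U$. Call a triangle *double* if it is not in $S$ and has at least two edges in $\mathcal E$. Double triangles have total $p$-mass $O(q^2V)$. We have
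$$L(X_UY_S)=E\Bigl[p_U^{-1}1\{U\subset\mathcal M\}\prod_{e\in S}\bigl(p_e^{-1}1\{e\in\mathcal M\}-1\bigr)\Bigr].$$
By (i), partitions with at least $k=\lceil\beta\gamma V/8\rceil$ double triangles contribute at most $C^{\gamma V}(Cq^2V/k)^k$. This is less than $\beta^{\gamma V}/2$ for small $\gamma$.

Classify the other partitions by their set $Q$ of double triangles. For $\alpha\in\mathcal E$ and $e\in S$ put
$$P_\alpha=\sum_{f:\,f\cap\mathcal E=\{\alpha\}}p_fu^{f\setminus\alpha},\qquad P_e=\prod_{\alpha\in e}P_\alpha.$$
Sum over the ways of covering the rest of $\mathcal E$, and take out the monomial formed by all edges of $U$, $Q$ and $\mathcal E$. A triangle $e\in S$ that is edge-disjoint from $Q$ gives the factor $1-p_e-P_e$. Each other $e\in S$ gives $-\prod P_\alpha$ over its edges not in $Q$. Each remaining edge of $G$ gives $P_\alpha$.

Expand the factors of the second kind into monomials. Their coefficients have absolute sum at most one, and $\sum_Qp_Q\le e^{O(q^2V)}$. So, up to a factor $C^{\gamma V}$, it suffices to bound $|L(u^{\Gamma_0}\Psi)|$, where
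$$\Psi=\prod_{e\in S_1}(1-p_e-P_e)\prod_{\alpha\in G_1}P_\alpha.$$
Here $S_1\subset S$ has at least $\beta\gamma V/2$ members, $G_1\subset G\subset\Gamma_0$, $\mathcal E\subset\Gamma_0$ and $|\Gamma_0\setminus G_1|=O(\gamma V)$.

*Step 2: equalizing degrees.* Put $\xi=(3/V)\sum_{f\cap\mathcal E=\emptyset}p_fX_f$. If $\Gamma\supset\mathcal E$ and $b=(V-|\Gamma|)/3$, then $L(u^\Gamma\xi)=(3b/V)L(u^\Gamma)$. Let $b_0=(1+O(q))V/3$ be the value of $b$ for the terms of highest degree in $u^{\Gamma_0}\Psi$. It is an integer, and a term containing $l$ of the factors $1-p_e$ has $b=b_0+2l$.

Apply the preceding identity $2l$ times, and use
$$\frac{b_0!\,b_0^{2l}}{(b_0+2l)!}=\frac{b_0!}{b_0^{b_0}}\oint_{|\zeta|=1}e^{b_0\zeta}\zeta^{-b_0-2l}\frac{d\zeta}{2\pi i\zeta}.$$
This gives
$$
|L(u^{\Gamma_0}\Psi)|\le C\sqrt V\max_{|\zeta|=1}e^{-b_0|\zeta-1|^2/2}|L(u^{\Gamma_0}\Psi_\zeta)|,\tag{A.2}
$$
where $\Psi_\zeta=\prod_{S_1}D_e\prod_{G_1}P_\alpha$ and
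$$D_e=(1-p_e)\Bigl(\frac{V\xi}{3b_0\zeta}\Bigr)^2-P_e.$$

*Step 3: a mean square bound.* Let the $u_\alpha$ be independent and uniform on the circle of radius $(2q)^{-1/2}$. Monomials are orthogonal, so
$$|L(u^{\Gamma_0}\Psi_\zeta)|^2\le E|\Psi_\zeta|^2\sum_{\Gamma\cap\Gamma_0=\emptyset}(2q)^{|\Gamma|}L(u^{\Gamma_0\cup\Gamma})^2 .$$
By (i), the sum is at most $e^{2qV+O(\gamma V)}E\prod_x\phi_x$. Here $\phi_x=\exp(C\deg_\Gamma(x)^2/\Delta)$, and $\Gamma$ contains each edge independently with probability $2q/(1+2q)$.

Each edge affects two factors, so the generalized Hölder inequality of Finner (1992) gives $E\prod\phi_x\le\prod(E\phi_x^2)^{1/2}$. Further, $E\phi_x^2\le e^{O(q^2\Delta)}$. For degrees up to a large constant times $q\Delta$ this is immediate. A larger degree $i$ has probability at most $(Cq\Delta/i)^i$, while $\phi_x^2\le C^i$. Thus
$$
|L(u^{\Gamma_0}\Psi_\zeta)|^2\le e^{2qV+O(\gamma V)}E|\Psi_\zeta|^2.\tag{A.3}
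$$

*Step 4: reduction to step functions.* On the probability space $([n]\setminus\{o\},\pi)$ define the symmetric kernel $z(x,y)=d_{xy}^{-1}\sum u_\alpha$, with zero diagonal. The sum is over the edges on $xy$ outside $\mathcal E$. Write $\circ$ for composition of kernels, $\|\cdot\|$ for the $L^2$ norm and $\int$ for the mean. We have $|z|\le q^{-1/2}$, $\xi=\operatorname{tr}(z\circ z\circ z)+o(1)$, and $P_\alpha=(z\circ z)(x,y)+o(1)$ for $\alpha$ on $xy$. The members of $S_1$ through $o$ contribute a factor $e^{o(V)}$, and we omit them.

By the weak regularity lemma (Frieze and Kannan, 1999), some partition into at most $\log n$ classes makes the classwise average of $z$ differ from $z$ by $o(1)$ in cut norm. Since the kernels are bounded, the same holds in operator norm. After rounding its values, this average is one of $e^{o(V)}$ symmetric step functions $m$, and
$$\|z-m\|_{\rm op}=o(1),\qquad\operatorname{Re}\int z\bar m=\|m\|^2+o(1).$$

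Fix $m$. We can write $\int z\bar m=\sum c_\alpha u_\alpha$ with $\sum|c_\alpha|^2\le(\|m\|^2+o(1))/V$, and $Ee^{\operatorname{Re}(cu_\alpha)}\le e^{|c|^2/(8q)}$. So the event that $z$ is approximated by $m$ has probability at most $\exp\{-2qV\|m\|^2+o(V)\}$. On this event $\|z\circ z-h\|=o(1)$, where $h=m\circ m$.

The function $\psi(y)=y-1-\frac14\min\{(y-1)^2,1\}$ is Lipschitz and bounded below on $[0,\infty)$, and $\log y\le\psi(y)$. By the choice of $G$,
$$\prod_{G_1}|P_\alpha|^2\le\exp\Bigl\{2qV\int\psi(|h|)+O(\gamma V)\Bigr\}.$$
The contribution of $m$ to (A.3) is therefore at most
$$
e^{-2qVJ(m)+O(\gamma V)}\sup\prod_{S_1}|D_e|^2,\tag{A.4}
$$
where the supremum is over the event and
$$J(m)=\|m\|^2-\int|h|+\tfrac14\int\min\{(|h|-1)^2,1\}.$$
Note that
$$
\int|h|\le\|h\|\le\|m\|_{\rm op}\|m\|\le\|m\|^2\le\int|h|+J(m).\tag{A.5}
$$
Always $|D_e|\le Cq^{-3}$. So if $J(m)\ge\gamma^{1/6}$ or $|\zeta-1|\ge\gamma^{1/6}$, the contribution to (A.2) is at most $\exp(-\gamma^{5/6}V/2)$, which is negligible.

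*Step 5: the remaining kernels.* Let $\gamma\to0$, after $n\to\infty$, with $J(m)\to0$ and $\zeta\to1$. Then $|h|\to1$ in measure. By (A.5), its variance is at most $2J\int|h|+J^2$. Hence all quantities in (A.5) tend to one.

The singular value decomposition of a complex symmetric kernel (Takagi's factorization) now gives $m=\varphi\otimes\varphi+m'$ with $\|\varphi\|=1$ and $\|m'\|\to0$. With $c=\int\varphi^2$, we get $\|h-c\,\varphi\otimes\varphi\|\to0$ and $\xi-c^3\to0$. Since $|h|\to1$ in $L^2$, we have $|c|\to1$ and $|\varphi|\to1$ in $L^2$. Consequently $\int|\varphi^2-c|\to0$.

Let $xyw$ be the points of a uniform member $e$ of $S_1$. Each of them has density $O(\beta^{-2})$ with respect to $\pi$. The Cauchy–Schwarz inequality, applied to the rows of $m'$, shows that $h(x,y)-c\varphi(x)\varphi(y)\to0$ in mean. The pair $xy$ has a density bounded in terms of $\beta$ and $\gamma$, so $P_\alpha-h(x,y)=o(1)$ in mean for the edge $\alpha$ of $e$ on $xy$.

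By Hölder's inequality, both $P_e-c^3\varphi(x)^2\varphi(y)^2\varphi(w)^2$ and $P_e-c^6$ tend to zero in $L^{1/3}$. Since $\xi^2-c^6\to0$, the mean of $|D_e|^{1/3}$ over $S_1$ tends to zero. The inequality of arithmetic and geometric means gives $\prod_{S_1}|D_e|\le\eta^{\beta\gamma V}$, where $\eta\to0$ as $\gamma\to0$. With (A.2)–(A.4), this proves the claim. ∎

**Proof of claim (iii).** Let $\mathcal R$ be the maximum of $|L(X_UY_S)|/(M\omega(S))$ over lists with $|S|\le\gamma V+3$. By hypothesis,
$$|L(X_UY_S)|\le M(K+1)^{|S|}.$$
Let $S_0$ be the set of members with weight less than $K'$. The displayed bound shows that the ratio is at most one if $|S_0|\le\beta|S|$. If $|S|>\gamma V$ and $|S_0|>\beta|S|$, expand the factors outside $S_0$ as $X_f-1$ and apply (ii). This gives the bound $2^{|S|}\beta^{\gamma V}\le\varepsilon^{|S|}$, so again the ratio is at most one.

Now let $|S|\le\gamma V$. Call $e\in S$ *usable* if it shares no edge with another member of $U$ or $S$, and $\ell(e)\le2\vartheta K'/\varepsilon$. All members of $S_0$ are usable. Call a usable $e$ *light* if it has two points, different from $o$, with load at most $\vartheta$. Apply (3.5) to a usable $e$ with $\Phi=X_UY_{S-e}$, taking those two points as $y,z$ if $e$ is light.

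Replacing $e$ by at most four triangles changes $O(1)$ loads by $O(1/\Delta)$. At a point $w$ this multiplies at most $\Delta\ell(w)$ weights by $1+O(1/(\Delta\ell(w)))$ each, a total factor $O(1)$. In addition, at most twelve old members lose edge-disjointness. So $\omega(S)$ grows by a factor of at most $C(K'/\varepsilon)^{17}$.

Except with probability $O(\rho+\gamma/\vartheta)$, the nine new edges are unused and the primed points have load at most $\vartheta/2$. Here $\rho=O(\vartheta K/\varepsilon)$. By the choice of constants, the exceptional outcomes and the last sum in (3.5) contribute at most $\varepsilon\mathcal R$ to the ratio.

For the other outcomes, expand each of the displayed factors $X$ in (3.5) as $1+Y$. Every new member has weight $O(\omega_e)$, and $\omega_{f_0}\le2\varepsilon$. So the lists containing $f_0,f_1$ have weight $O(K^2\varepsilon\,\omega(S))$. The lists containing $g_2,g_3$ have weight $O(K^2\omega_{g_3}\omega(S))$. If $e$ is light, then $\omega_{g_3}\le3\varepsilon$. If $e\in S_0$, then $g_2$ is light in the new list.

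Let $\mathcal R_1$ be the largest ratio over lists with a light member. We have shown that
$$\mathcal R_1\le\max\{1,CK^2\varepsilon\mathcal R\},\qquad\mathcal R\le\max\{1,CK^3\mathcal R_1+CK^2\varepsilon\mathcal R\}.$$
Since $\varepsilon=K^{-10}$, it follows that $\mathcal R\le CK^3$. ∎

### A.3. Proof of Theorem 3

Let $L'$ be a linear functional that vanishes on monomials with a repeated variable. Let $M_k(L')$ be the maximum of $|L'(Y_S)|$ over sets of $k$ edge-disjoint triangles. Suppose that $L'$ satisfies (3.3) with error at most $\eta$ for monomials $\Phi$ of degree at most $3k+9$. The derivation of (3.5) used only linearity and (3.3), so it applies to $L'$.

If new triangles in (3.5) create overlaps, expand their factors and those of the at most twelve old triangles they meet in terms of the $X_f$. Delete monomials with repeated variables and return to the $Y_f$. For $1\le k\le(\log n)^2$ this gives
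$$
M_k\le C(M_{k+1}+M_{k+2}+M_{k+3})+n^{-1/2}\max_{k-13\le j\le k+3}M_j+O_k(\eta).\tag{A.6}
$$

First take $L'=L$, so that $\eta=0$. Fix $k_0$, put $w_k=(2/K)^kn^{-\min(k,k_0)/30}$, and maximize $M_k/w_k$ over $k\le(\log n)^2$. The ratio is one at $k=0$. By Theorem 2 it is at most one for the last three values of $k$. For the other values, (A.6) bounds it by half the maximum. Hence
$$
M_k(L)\le n^{-k/30}\quad\text{for each fixed }k.\tag{A.7}
$$
Next suppose that $L'(1)=0$. The same argument with weights $K^{-k}$ gives, for fixed $k_0$,
$$
\max_{k\le k_0}M_k(L')=O\Bigl(\eta+\max_{k_0<k\le k_0+3}M_k(L')\Bigr).\tag{A.8}
$$

Put $H(a)=R(d-a)-R(d)-\sum_v a_v\log r_v$. For edge sets $\Gamma$ of bounded size, with multiplicity vector $a$, define $\tilde L(u^\Gamma)=e^{H(a)}$. By Lemma 1 below, $\tilde L$ satisfies (3.3) with error $O(n^{-50})$, and derivatives of $H$ of order $j\ge1$ are $O(n^{-j/4})$. Since $\tilde L(Y_S)$ is a difference of $e^H$ of order $|S|$, we get $M_k(\tilde L)=O(n^{-k/4})$.

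Apply (A.8) to $L-\tilde L$ with a fixed $k_0\ge\max(k,1500)$, and use (A.7). This gives $L(X_S)=\tilde L(X_S)+O(n^{-50})$ for $|S|\le k$. As $\tilde L(X_S)=1+o(1)$ for edge-disjoint $S$, the theorem follows. ∎

**Lemma 1.** *On the set of $d'$ in Theorem 1, every derivative of $F_g$ of fixed order $j\ge1$, with $g+j\ge2$, is $O((\lambda^2\sqrt n)^{-(g+j-1)})$. If $d'$ is integral and $d'_{xy}\ge1$, then*
$$
\sum_wd'_{xw}d'_{yw}\exp\{R(d'-1_{xyw})-R(d')\}=1+O(n^{-50}),\tag{A.9}
$$
*where terms with zero coefficient are omitted. Moreover, $R(d)-F_0(d)=O(V/n)$.*

**Proof.** Insert (3.2) into the exact recursion $Z(d)=\sum_wd_{xw}d_{yw}Z(d-1_{xyw})$ and compare homogeneous parts. Lattice directions are dense in the cone. So throughout the cone, as an identity of formal power series in $\hbar$,
$$
\sum_wd_{xw}d_{yw}\exp\Bigl\{\sum_{g\ge0}\sum_{j\ge1}\hbar^{g+j-1}\frac{(-\partial_{xyw})^jF_g}{j!}\Bigr\}=1,\tag{A.10}
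$$
where $\partial_t=\sum_{v\in t}\partial_v$. Assign the weight $g+j-1$ to a derivative of $F_g$ of order $j$.

Let $d'>0$, which lies in the cone by Theorem 1. We use induction on $g$, and for each $g$ on $j$. Take the coefficient of $\hbar^g$ in (A.10) and apply $j-1$ partial derivatives, denoted by $\partial^{j-1}$. The result expresses $(I+T)\nabla\partial^{j-1}F_g$ through derivatives that are already bounded.

Consider a term in which $i\in\{0,1,2\}$ derivatives fall on $d_{xw}d_{yw}$. Apart from $p_{xyw}$, its other factors have total weight $g+j-1-i$. If $i\ge1$, only one $w$ contributes, and the differentiated coefficient times $p_{xyw}$ is $O(\lambda^{-2i}/n)=O((\lambda^2\sqrt n)^{-i})$. Every term thus has the required order. The bound on $(I+T)^{-1}$ completes the induction. The functions and the bounds extend to $d'\ge0$ by continuity.

Taylor expansion now gives (A.9), because the terms of total weight $1,\dots,100$ cancel by (A.10). For $g\ge2$, Euler's relation gives $(1-g)F_g=\sum_v d_v\partial_vF_g=O(V/n)$. Finally, $I+T=\operatorname{diag}(d)^{-1}\sum_t\mu_t1_t1_t^\top$ has positive eigenvalues, bounded away from zero and infinity. Since $\operatorname{tr}T=0$ and $\operatorname{tr}T^2=O(n)$, we have $F_1=O(n)$. ∎

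### A.4. Proof of Theorem 4

Put $\mathcal D(d)=\log Z(d)-\log\iota-R(d)$. We first show that $\mathcal D(\mathbf 1)=O(n^{-2})$, and then evaluate $R(\mathbf 1)$.

*The starting point.* Let $d=\Lambda\mathbf 1$, where $\Lambda=\lambda^2$, $\lambda\equiv1\pmod6$ and $n^{20}\le\lambda<n^{20}+6$. Then $d\in\mathfrak L$, and $\mu_t=\Lambda/\nu$ in (3.1). If some $\theta_t$ is farther than $\Lambda^{-2/5}$ from $2\pi\mathbb Z$, the integrand has modulus at most $\exp(-n^7/C)$. This is negligible against the Gaussian integral, which is $\exp(-O(n^2\log n))$.

Otherwise, (2.2) puts $\theta$ within $O(\Lambda^{-2/5})$ of a point of $(\pi/3)\mathbb Z^N$, and this point must be one of the $\iota$ peaks. There the cubic remainder in the exponent is $O(n^2\Lambda^{-1/5})$. Gaussian integration and Stirling's formula give $\log Z=\log\iota+F_0+F_1+O(n^{-2})$. By Lemma 1 and Euler's relation, the other $F_g$ are $O(n^2/\Lambda)$. Hence $\mathcal D(d)=O(n^{-2})$.

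*The path.* Write $d_{xy}=\lambda_x\lambda_y$. Lower the $\lambda_x$ by six, one point at a time, and repeat until all equal one. While treating a point $o$, lower the entries $d_{oy}$ in single steps of six. This gives a path to $\mathbf 1$ with $O(n^{42})$ steps of the form $d'=d-6\cdot1_{xy}$. Every multigraph on it satisfies (A1).

Suppose that $|\mathcal D(d)|\le1$. Then (A2) holds for $d$, by Lemma 1. Let $a$ and $b$ be the multigraphs formed by $\mathcal A$ and $\mathcal B$ in (2.2). Then $b\le d$, $a\le d'$ and $d-b=d'-a$. Theorem 3 gives $\mathcal D(d-b)=\mathcal D(d)+O(n^{-50})$.

Since $Z(d')\ge Z(d'-a)$ and $R(d')-R(d'-a)=O(\log n)$, condition (A2) holds for $d'$ too. A second application of Theorem 3 gives $\mathcal D(d')=\mathcal D(d)+O(n^{-50})$. By induction, $\mathcal D(\mathbf 1)=O(n^{-2})$, and (A2) holds at $\mathbf 1$. There $p_f=1/\nu$, so Theorem 2 gives $P(S\subset\mathcal M)\le(K/\nu)^{|S|}$.

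*The constants.* At $d=\mathbf 1$, the operator $\nu T$ is the adjacency matrix of the line graph of $K_n$. So $I+T$ has eigenvalues $3$, $2(n-3)/\nu$ and $(n-4)/\nu$, with multiplicities $1$, $n-1$ and $N-n$. Therefore
$$
\begin{aligned}
F_0(\mathbf 1)&=\frac N3\log\frac\nu{e^2}=\frac N3\log\frac n{e^2}-\frac n3+O(n^{-1}),\\
F_1(\mathbf 1)&=-\frac12\log\iota+\frac{n+1}2+O(n^{-1}).
\end{aligned}\tag{A.11}
$$

Now take $d=\Lambda\mathbf 1$ for a fixed integer $\Lambda\ge1$. Define $L^*(u^\Gamma)=e^{H^*(a)}$, with $H^*$ as in Lemma 2 below. It satisfies (3.3) with error $O(n^{-3})$. Also $M_k(L^*)=O(n^{-k/5})$, because $H^*$ has degree five and coefficients $O(1/n)$. Applying (A.8) to $\tilde L-L^*$, which does not require (A2), gives
$$H(a)=H^*(a)+O(n^{-3})$$
for bounded unions $a$ of edge-disjoint triangles. For $\Lambda=1$, this and Theorem 3 prove (4.1).

For $\Lambda\ge6$ take $a=j1_t$ with $j=0,\dots,6$. By Lemma 1, $H(j1_t)$ equals its Taylor polynomial of degree six in $j$ up to $O(n^{-3})$. We may therefore compare the coefficients of $j$. With $\hbar=1/\Lambda$,
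$$-\sum_{g=1}^{100}\hbar^g\partial_vF_g(\mathbf 1)=-\frac{\hbar^2}{6\nu}+\frac1{\nu^2}\Bigl(-\frac23\hbar^2+\frac23\hbar^3+\frac1{12}\hbar^4\Bigr)+O(n^{-3}).$$
Using one hundred fixed values of $\Lambda$, we may also compare the coefficients of $\hbar^g$. Since $(1-g)F_g(\mathbf 1)=N\partial_vF_g(\mathbf 1)$,
$$
\begin{aligned}
\sum_{g=2}^{100}F_g(\mathbf 1)&=-\frac N{6\nu}+\frac N{\nu^2}\Bigl(-\frac23+\frac13+\frac1{36}\Bigr)+O(n^{-1})\\
&=-\frac n{12}-\frac{17}{72}+O(n^{-1}).
\end{aligned}
$$
Adding $\log\iota$ and the two terms in (A.11) gives (1.1). ∎

For the last lemma, regard $a$ as a symmetric matrix with zero diagonal and row sums $\delta_x$, and put $b=a^2$. For a given pair $xy$ write
$$A=a_{xy},\qquad B=b_{xy},\qquad\sigma=\delta_x+\delta_y,\qquad\kappa=b_{xx}+b_{yy},$$
$$\chi=(a\delta)_x+(a\delta)_y,\qquad\tau=(a^3)_{xx}+(a^3)_{yy},$$
$$(J_1,J_2,J_3)=\sum_wa_{xw}a_{yw}\,(\delta_w,\ a_{xw}+a_{yw},\ b_{xw}+b_{yw}).$$
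Let $\mathsf D$ denote the increment of a function of $a$ when $1_{xyw}$ is added for a point $w\ne x,y$ with $\delta_w=0$. Direct expansion gives the following increments.

| Polynomial | Increment $\mathsf D$ |
|---|---|
| $s_1=\sum_va_v$ | $3$ |
| $s_2=\sum_va_v^2$ | $2A+3$ |
| $s_3=\sum_va_v^3$ | $3A^2+3A+3$ |
| $s_4=\sum_z\delta_z^2$ | $4\sigma+12$ |
| $s_5=\frac16\operatorname{tr}a^3$ | $A+B+1$ |
| $s_6=\sum_z\delta_z^3$ | $6(\delta_x^2+\delta_y^2)+12\sigma+24$ |
| $s_7=\frac12\delta^\top a\delta$ | $2\chi+\delta_x\delta_y+4\sigma+4A+12$ |
| $s_8=\sum_z\delta_zb_{zz}$ | $2A\sigma+2\sigma+2\kappa+8A+12$ |
| $s_9=\frac12\sum_z\delta_z(a^3)_{zz}$ | $J_1+\sigma(A+B+1)+\tau+6A+4B+6$ |
| $s_{10}=\operatorname{tr}a^4$ | $8(a^3)_{xy}+8\kappa+4A^2+24A+8B+18$ |
| $s_{11}=\sum_va_v^2b_v$ | $J_2+2AB+B+A^2+4A+3$ |
| $s_{12}=\sum_zb_{zz}^2$ | $4(A+1)\kappa+8(A+1)^2+4$ |
| $s_{13}=\sum_va_vb_v^2$ | $B^2+2J_3+J_2+2AB+2B+2A^2+5A+3$ |

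**Lemma 2.** *Let $\hbar=1/\Lambda$ and $H^*=H_1/\nu+H_2/\nu^2$, where*
$$
\begin{aligned}
H_1={}&\hbar(\tfrac14s_4-s_2)+\hbar^2(\tfrac12s_2-s_5-\tfrac16s_1),\\
H_2={}&\hbar(\tfrac34s_4-\tfrac13s_1^2-2s_2)\\
&+\hbar^2(\tfrac1{12}s_6+s_7-\tfrac32s_8+2s_3-6s_5-\tfrac12s_4+4s_2-\tfrac23s_1)\\
&+\hbar^3(2s_{11}-s_9-\tfrac14s_{10}+\tfrac14s_{12}+\tfrac12s_8-s_3+4s_5-\tfrac52s_2+\tfrac23s_1)\\
&+\hbar^4(\tfrac12s_{13}-\tfrac12s_{11}-\tfrac12s_5-\tfrac16s_3+\tfrac14s_2+\tfrac1{12}s_1).
\end{aligned}
$$
*Put $k_w=(1-\hbar a_{xw})(1-\hbar a_{yw})$. For multigraphs $a$ with a bounded number of edges,*
$$\frac1\nu\sum_{w\ne x,y}k_w\exp\{H^*(a+1_{xyw})-H^*(a)\}=1+O(n^{-3}).$$

**Proof.** For general $w\ne x,y$, the increment of $H_1$ is $\mathsf DH_1+\eta_w$, where
$$\eta_w=\hbar\delta_w-2\hbar(a_{xw}+a_{yw})-\hbar^2(b_{xw}+b_{yw}).$$
Only $O(1)$ points have $\delta_w\ne0$. So the left side equals
$$e^{\mathsf DH^*}\{1+K_1/\nu+K_2/\nu^2+O(n^{-3})\},$$
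where
$$
\begin{aligned}
K_1=\sum_{w\ne x,y}(k_w-1)={}&-\hbar(\sigma-2A)+\hbar^2B,\\
K_2=\sum_{w\ne x,y}k_w\eta_w={}&\hbar(2s_1-3\sigma+4A)+\hbar^2(3\kappa+6B+A\sigma-4A^2-2\chi)\\
&+\hbar^3\bigl(\tau+2(a^3)_{xy}+J_1-2J_2-A\kappa-2AB\bigr)-\hbar^4J_3.
\end{aligned}
$$
The table, together with $\mathsf D(s_1^2)=6s_1+9$, gives $\mathsf DH_1=-K_1$ and $\mathsf DH_2=K_1^2/2-K_2$. This proves the lemma. ∎

## References

Alweiss, R., Lovett, S., Wu, K. and Zhang, J. (2021). Improved bounds for the sunflower lemma. *Ann. of Math.* **194**.

Barvinok, A. and Hartigan, J. A. (2010). Maximum entropy Gaussian approximations for the number of integer points and volumes of polytopes. *Adv. in Appl. Math.* **45**.

Borot, G. and Guionnet, A. (2013). Asymptotic expansion of β matrix models in the one-cut regime. *Comm. Math. Phys.* **317**.

Chatterjee, S. and Varadhan, S. R. S. (2011). The large deviation principle for the Erdős–Rényi random graph. *European J. Combin.* **32**.

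Eberhard, S., Manners, F. and Mrazović, R. (2019). Additive triples of bijections, or the toroidal semiqueens problem. *J. Eur. Math. Soc.* **21**.

Finner, H. (1992). A generalization of Hölder's inequality and some probability inequalities. *Ann. Probab.* **20**.

Frieze, A. and Kannan, R. (1999). Quick approximation to matrices and applications. *Combinatorica* **19**.

Graver, J. E. and Jurkat, W. B. (1973). The module structure of integral designs. *J. Combin. Theory Ser. A* **15**.

Heinlein, D. and Östergård, P. R. J. (2023). Enumerating Steiner triple systems. *J. Combin. Des.* **31**.

Jain, V. and Pham, H. T. (2024). Optimal thresholds for Latin squares, Steiner triple systems, and edge colorings. *Proc. SODA 2024*.

Kaski, P. and Östergård, P. R. J. (2004). The Steiner triple systems of order 19. *Math. Comp.* **73**.

Keevash, P. (2018). Counting designs. *J. Eur. Math. Soc.* **20**.

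Keevash, P. (2022). The optimal edge-colouring threshold. Preprint.

Kuperberg, G., Lovett, S. and Peled, R. (2017). Probabilistic existence of regular combinatorial structures. *Geom. Funct. Anal.* **27**.

Kwan, M. (2020). Almost all Steiner triple systems have perfect matchings. *Proc. Lond. Math. Soc.* **121**.

Lee, H. (2026). Matching statistics in regular hypergraphs and applications. arXiv:2611.17197.

Lee, Y. K., Mammen, E., Nielsen, J. P. and Park, B. U. (2015). Asymptotics for in-sample density forecasting. *Ann. Statist.* **43** 620–651.

Liebenau, A. and Wormald, N. (2024). Asymptotic enumeration of graphs by degree sequence, and the degree sequence of a random graph. *J. Eur. Math. Soc.* **26**.

Linial, N. and Luria, Z. (2013). An upper bound on the number of Steiner triple systems. *Random Structures Algorithms* **43**.

Radhakrishnan, J. (1997). An entropy proof of Bregman's theorem. *J. Combin. Theory Ser. A* **77**.

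Wilson, R. M. (1974). Nonisomorphic Steiner triple systems. *Math. Z.* **135**.
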